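\documentclass[12pt,leqno]{article}
\usepackage{amsfonts,amsmath,amssymb}

\newcommand{\qed}{\hfill\hbox{\rule{5pt}{8pt}}\medskip}
\newcommand{\C}{{\bf C}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\z}{\zeta}
\newcommand{\wt}{\widetilde}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\lz}[1]{\langle #1\rangle}

\begin{document}

\begin{center}
{\large \bf A Mordell--Lang theorem for values of $q$-zeta functions\\
and of solutions of $q$-difference systems}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\bf 1. Introduction}
\end{center}

In a paper printed in 1753, Euler \cite{Eu} tried to build the logarithm to the base $a$ out of the values it ought to take at the powers of $a$. He arrived at the series
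$$
S(x)=\frac{1-x}{1-a}+\frac{(1-x)(a-x)}{a-a^3}
+\frac{(1-x)(a-x)(a^2-x)}{a^3-a^6}+\cdots,
$$
for which indeed $S(1)=0$, $S(a)=1$, $S(a^2)=2$, and so on. Away from these points the attempt fails, and at $x=0$ the series has the finite sum $-\sum_{n\ge1}1/(a^n-1)$. Two features of this example are typical of $q$-series. Rational values come in whole geometric progressions, and it is hard to say anything about the other values. The irrationality of $S(0)$ for integers $a\ge2$ had to wait for Erd\H os \cite{Er}.

The sum $S(0)$ is the weight one member of a family. Kaneko, Kurokawa and Wakayama \cite{KKW} studied the $q$-analogues
$$
\z_q(s)=\sum_{n=1}^\infty\frac{q^{n(s-1)}}{[n]_q^s},\qquad
\z_q(s;a)=\sum_{n=0}^\infty\frac{q^{(n+a)(s-1)}}{[n+a]_q^s}
\qquad\Big([x]_q=\frac{1-q^x}{1-q}\Big)
$$
of the Riemann and Hurwitz zeta functions, and found $\z_q(-m)$ in closed form. The values at positive integers are much less accessible, and Zudilin \cite{Z1} raised the problem of their linear and algebraic independence for algebraic $q$. Nesterenko's theorem \cite{N} settles the part coming from modular forms. For the rest, the available results \cite{Bz,Bo,PV,KRZ} require $1/q$ to be an integer or to resemble one, and they either concern small weights or give only a lower bound for a dimension. For the classical Hurwitz function, Milnor \cite{Mi} conjectured that the rational linear relations among the values at rational arguments all follow from the distribution relations.

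In this article we determine, for every algebraic $q$ and in all weights, the linear relations of bounded length among $q$-Hurwitz zeta values over a number field, once finitely many geometric progressions of arguments have been set aside. They are the expected ones. We deduce this from a general theorem on linear $q$-difference systems in any number of variables: {\em up to multiplication of the variables by powers of $q$, all relations of bounded degree among the values at regular points over a number field are specializations of functional identities on finitely many cosets of subtori.} The statement has the shape of the Mordell--Lang theorem for tori \cite{L}. It applies equally to basic hypergeometric series of any order, with all parameters varying.

To fix notation, let $0<|q|<1$ and $\partial=z\,d/dz$, and put
$$
R_k(z)=\partial^{k-1}\frac{z}{1-z},\qquad
L_k(z)=\sum_{n=0}^\infty R_k(q^nz)\qquad(k\ge1).
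$$
The function $L_k$ is meromorphic, with poles of order exactly $k$ at $1,q^{-1},q^{-2},\ldots$ and no others. Since $x^{s-1}/(1-x)^s=\sum_j\binom{j}{s-1}x^j$, we have for integers $s\ge2$
\begin{equation}\label{eq:tri}
\z_q(s;a)=(1-q)^s\,\binom{\partial}{s-1}L_1(z)\Big|_{z=q^a}.
\end{equation}
So $\z_q(2;a),\ldots,\z_q(s;a)$ and $L_2(q^a),\ldots,L_s(q^a)$ differ by an invertible triangular matrix over $\Q(q)$. Directly from the definition we get the shift and distribution relations
\begin{equation}\label{eq:dist}
L_k(z)-L_k(qz)=R_k(z),\qquad
b^kL_k(z^b)=\sum_{\omega^b=1}\sum_{j=0}^{b-1}L_k(\omega q^{j/b}z)\quad(b\ge1).
\end{equation}

We first record the functional independence that we shall need. In the next section we state the general theorem (Theorem 1), apply it to $q$-zeta values (Theorem 2) and to basic hypergeometric series (Theorem 3), and then prove it.

\medskip
\noindent {\bf Proposition 1.} \begin{em}Let $0<q<1$, let $a_1,\ldots,a_r$ be real numbers distinct modulo $\Z$, and let $b_1,\ldots,b_r$ be non-zero integers. Then $1$ and the functions $y_{ik}(x)=L_k(q^{a_i}x^{b_i})$ are linearly independent over $\C(x)$. If moreover $a_i+a_j\notin\Z$ for $i\ne j$, then the $y_{ik}$ are algebraically independent over $\C(x)$.\end{em}

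\medskip
\noindent {\it Proof.} ~Let $G=\sum C_{ik}(x)y_{ik}$, with rational coefficients not all zero. Among the indices $i$ which occur, choose one with $|b_i|$ maximal. Write $b=b_i$, let $\omega$ be a primitive $|b|$-th root of unity, and put $x_n=\omega q^{-(a_i+n)/b}$ for $n\in\Z$. The function $y_{ik}$ has a pole of order $k$ at $x_n$ when $n\ge0$, and no pole there when $n<0$.

Suppose that $x_n$ is a pole of some $y_{jk}$ occurring in $G$ with $j\ne i$. Then $x_n^{b_j}>0$, so $b_j=\pm b$. The sign $+$ would give $a_i-a_j\in\Z$. The sign $-$ gives $a_i+a_j\in\Z$ and $n\le-a_i-a_j$. Hence $G$ has a pole at $x_n$ for all large $n$, which proves the first assertion. Under the additional hypothesis, $G$ is also holomorphic at $x_n$ for all large $-n$. As $qx_n=x_{n-b}$, no function $G+p$ with $p\in\C(x)$ is then invariant under $\sigma:x\mapsto qx$.

We finish with the difference form of Ostrowski's argument (cf.~\cite[Prop.~3.1]{HS}). By \eqref{eq:dist}, $\rho_{ik}=\sigma y_{ik}-y_{ik}$ is rational. Suppose there is a non-zero relation $P(x,Y)$ among the $y_{ik}$. Take one whose leading monomial in the graded lexicographic order is least, with leading coefficient $1$. Then $P(qx,Y+\rho)$ is a relation with the same leading term, so it equals $P$. Let $P_t$ and $P_{t-1}$ be the top two homogeneous parts of $P$. It follows that $P_t$ has constant coefficients and that
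$$\sigma P_{t-1}+\sum\rho_{ik}\,\frac{\partial P_t}{\partial Y_{ik}}=P_{t-1}.$$
The coefficient of a suitable monomial gives $\sigma p+\sum c_{ik}\rho_{ik}=p$, with $p\in\C(x)$ and constants $c_{ik}$ not all zero. Thus $\sum c_{ik}y_{ik}+p$ is invariant, a contradiction. \qed

\begin{center}
{\bf 2. Main results}
\end{center}

From now on $K\subset\C$ is a number field, $q\in K$, $0<|q|<1$, and $\ell=\log(1/|q|)$. We write $h$ for the absolute logarithmic Weil height. Let
$$T=(\C^*)^r,\qquad T(K)=(K^*)^r,\qquad \G=(q^{\Z})^r.$$
For $z\in T$ put $\lz z=\max_i\big|\log|z_i|\big|$, and let $\sigma_iz$ be the point obtained by multiplying $z_i$ by $q$. A {\it coset} is a translate of a connected algebraic subgroup of $T$. Single points and $T$ itself are cosets.

A {\it $q$-system} over $K$ is a column $f$ of meromorphic functions $f_1,\ldots,f_m$ on $T$ with the following two properties.
\begin{itemize}
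\item[(A)] $f(\sigma_iz)=A_i(z)f(z)$ for $1\le i\le r$, where $A_i\in GL_m(K(z))$.
\item[(B)] $f_j=g_j/g_0$, where $g_0\ne0,g_1,\ldots,g_m$ are holomorphic on $T$ and satisfy $\log|g_j(z)|\le\kappa\lz z^2/\ell+\text{const}$ for some $\kappa\ge1$.
\end{itemize}
The growth in (B) is that of theta functions and of $(z;q)_\infty=\prod_{n\ge0}(1-q^nz)$. The {\it complexity} of $f$ is the largest of $r$, $m$, $\kappa$, $[K:\Q]$, $h(q)/\ell$, and the degrees of the numerators and denominators of the entries of the $A_i^{\pm1}$.

A point $\al$ is {\it regular} if $f$ is holomorphic at $\al$ and the $A_i^{\pm1}$ are defined at every point of $\G\al$. All points of $\G\al$ are then regular. A {\it relation} at a regular point $\al\in T(K)$ is a polynomial $c\in K[Y_1,\ldots,Y_m]$ with $c(f(\al))=0$. A relation of degree $\le d$ {\it lifts} to a coset $Z\ni\al$ if there is $C\in K[z,Y]$, of degree $\le d$ in $Y$, such that
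$$C(\al,Y)=c(Y),\qquad C(z,f(z))=0\quad\text{for all $z\in Z$ near $\al$}.$$

\noindent {\bf Theorem 1.} \begin{em}Let $f$ be a $q$-system over $K$ and let $d\ge1$. There are finitely many cosets $Z_1,\ldots,Z_M$ with the following property. Every regular point $\al\in T(K)$ lies on a translate $\g Z_i$ $(\g\in\G)$ to which all relations of degree $\le d$ at $\al$ lift. The number $M$ is bounded in terms of $d$ and the complexity of $f$.\end{em}

\medskip
The proof is given at the end of the paper. No independence of the $f_j$ is assumed, and nothing is assumed about the arithmetic of their Taylor coefficients.

\medskip
\noindent {\it Example.} ~Both points and larger cosets are needed. Let $\al\in K^*\setminus q^{\Z}$. The transcendental function $L_1(z)-L_1(z^2/\al)$ takes values in $K$ on the progression $\al q^{\Z}$, much as Euler's series does. If $q^{1/2}\in K$, then by \eqref{eq:dist} the independent functions $L_k(z_1),\ldots,L_k(z_5)$ become linearly dependent on the coset $\{(x^2,x,-x,q^{1/2}x,-q^{1/2}x)\}$.

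\medskip
\noindent {\bf Theorem 2.} \begin{em}Let $r,s,d\ge1$. There is a finite set $E\subset K^*/q^{\Z}$, containing the class of $1$ and of cardinality bounded in terms of $r$, $s$, $d$, $[K:\Q]$ and $h(q)/\ell$, with the following property. Let $\al_1,\ldots,\al_r\in K^*$ have classes outside $E$, and consider the numbers $L_k(\al_i)$, $1\le k\le s$, $1\le i\le r$.

\noindent {\rm 1)} Every $K$-linear relation among $1$ and these numbers is a linear combination of instances of \eqref{eq:dist} at algebraic points $z$.

\noindent {\rm 2)} If $q$ and the $\al_i$ are positive and $\al_i/\al_j\notin q^{\Z}$ for $i\ne j$, then $1$ and these numbers are linearly independent over $K$.

\noindent {\rm 3)} If in addition $\al_i\al_j\notin q^{\Z}$ for $i\ne j$, then these numbers satisfy no non-zero polynomial equation of degree $\le d$ over $K$.\end{em}

\medskip
\noindent {\it Proof.} ~The functions $1$ and $L_k(z_i)$ satisfy (A) by \eqref{eq:dist}. Put $e(z)=(z;q)_\infty$, so that $L_1=-\partial e/e$. Then $e^kL_k$ is a form of degree $k$ in $e,\partial e,\ldots,\partial^ke$. From the product we get $\log|e(z)|\le\lz z^2/(2\ell)+\lz z+\text{const}$, and then Cauchy's inequality gives $\log|\partial^je(z)|\le\lz z^2/\ell+\text{const}$. So (B) holds with $g_0=\prod e(z_i)^s$ and $\kappa=rs$. Every point with no coordinate in $q^{\Z}$ is regular.

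Apply Theorem 1 in degree $1$ and in degree $d$. Whenever a coordinate $z_i$ is equal to a constant in $K^*$ on one of the resulting cosets, put the class of that constant into $E$. Add the class of $1$.

If the $\al_i$ avoid $E$, then no coordinate is constant on the coset through $\al=(\al_i)$ which Theorem 1 provides. This coset therefore contains a curve $z_i=\al_ix^{b_i}$ with all $b_i\ne0$. A relation at $\al$ thus extends to a relation among the functions $L_k(\al_ix^{b_i})$, whose coefficients are Laurent polynomials in $x$ taking the given values at $x=1$. Linear relations extend to linear ones. Now 2) and 3) follow from Proposition 1.

For 1), use \eqref{eq:dist} with $b=|b_i|$ to rewrite the extended relation in terms of $1$ and functions $L_k(\be x^{\pm1})$, where for each sign the algebraic numbers $\be$ are distinct modulo $q^{\Z}$. These functions are linearly independent over $\C(x)$, because $L_k(\be x^{\pm1})$ has infinitely many poles of order $k$ shared with no other pair $(\be,\pm)$. So all coefficients of the rewritten relation vanish. No $\be$ lies in $q^{\Z}$, since no $\al_i$ does. We may therefore put $x=1$ in all the identities used. \qed

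The ratio $h(q)/\ell$ does not change when $q$ is replaced by $q^N$. This gives a result on the pieces into which the series for $\z_q(k)$ is cut by the residue classes modulo $N$:
$$
\z_q(k;a\bmod N):=\sum_{\substack{n\ge1\\ n\equiv a\ (N)}}\frac{q^{n(k-1)}}{[n]_q^k}
=[N]_q^{-k}\,\z_{q^N}\Big(k;\frac aN\Big)\qquad(1\le a\le N).
$$
By \eqref{eq:tri} and Theorem 2, with base $q^N$, $K=\Q(q)$ and $\al_i=q^{a_i}$, we obtain

\medskip
\noindent {\bf Corollary.} \begin{em}Let $0<q<1$ be algebraic, $s\ge2$ and $r,d\ge1$. There is a number $M$ such that, for every modulus $N$, the following holds after at most $M$ residue classes have been discarded. For any $r$ distinct remaining classes $a_i$, the numbers $1$ and $\z_q(k;a_i\bmod N)$ $(2\le k\le s,\ 1\le i\le r)$ are linearly independent over $\Q(q)$. If no two of the $a_i$ are opposite modulo $N$, then the $\z_q(k;a_i\bmod N)$ satisfy no non-zero polynomial equation of degree $\le d$ over $\Q(q)$.\end{em}

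\medskip
Our second application is to the basic hypergeometric series ${}_p\phi_{p-1}$,
$$
\Phi(x)=\sum_{n=0}^\infty t_nx^n,\qquad
t_n=\frac{(a_1;q)_n\cdots(a_p;q)_n}{(b_1;q)_n\cdots(b_{p-1};q)_n\,(q;q)_n},
$$
where $(a;q)_n=\prod_{0\le j<n}(1-aq^j)$. We continue it meromorphically and regard it as a function of $z=(a_1,\ldots,a_p,b_1,\ldots,b_{p-1},x)$.

\medskip
\noindent {\bf Theorem 3.} \begin{em}For every $p\ge1$ there are finitely many pairs $(u,c)$, with $0\ne u\in\Z^{2p}$ and $c\in\C^*$, such that
$$1,\ \Phi(x),\ \Phi(qx),\ \ldots,\ \Phi(q^{p-1}x)$$
are defined and linearly independent over $K$ at every $z\in(K^*)^{2p}$ which satisfies none of the conditions $z^u\in c\,q^{\Z}$.\end{em}

\medskip
\noindent {\it Proof.} ~Put $b_p=q$, $A(y)=\prod_{i=1}^p(1-a_iy)$, $B(y)=\prod_{j=1}^p(1-b_jy)$ and
$$\chi(y)=B(y/q)-xA(y)=\sum_{j=0}^p\chi_jy^j.$$
From $t_{n+1}/t_n=A(q^n)/B(q^n)$ we get $\sum\chi_j\Phi(q^jx)=0$. Here $\chi_0=1-x$ and $\pm\chi_p=q^{-p}\prod b_j-x\prod a_i$. Let $J$ be the companion matrix of $\chi/\chi_p$. The substitutions $x\mapsto qx$, $a_i\mapsto qa_i$ and $b_j\mapsto b_j/q$ multiply the column $(\Phi(q^jx))_{0\le j<p}$ by
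$$J,\qquad \frac{1-a_iJ}{1-a_i},\qquad\frac{1-b_jJ/q}{1-b_j/q}$$
respectively. We have $\det(1-yJ)=y^p\chi(1/y)/\chi_p$, and
$$\chi(1/a_i)=B(1/(qa_i)),\qquad \chi(q/b_j)=-xA(q/b_j).$$
So (A) holds. The matrices and their inverses are defined on $\G z$ unless one of $a_i$, $b_j$ $(j<p)$, $a_i/b_j$, $x$, $x\prod a_i/\prod b_j$ lies in $q^{\Z}$. These are conditions of the allowed form.

For (B), put $g_0=(x;q)_\infty\prod_{j<p}(b_j;q)_\infty$ and $\Psi=g_0\Phi$. For $|x|\le1/2$ the series shows that $\Psi$ is holomorphic and $\log|\Psi|\le O(1+\lz z^2)$. The equation
$$\Psi(x)=-\sum_{j=1}^p\chi_j\,(qx;q)_{j-1}\Psi(q^jx)$$
extends this to all $x$, in $O(1+\lz z)$ steps which each add $O(1+\lz z)$ to the bound. Also $g_0\Phi(q^jx)=(x;q)_j\Psi(q^jx)$.

Every proper coset lies in a set $z^u=c$. By Theorem 1 it remains to show that our $p+1$ functions are linearly independent over $\C(z)$. Suppose that $\sum_{j<p}P_j\Phi(q^jx)$ is a polynomial, the $P_j$ being polynomials not all zero. Write $\sum P_jy^j=\sum_{l=0}^{l_0}x^l\pi_l(y)$ with $\pi_{l_0}\ne0$. For large $n$, the coefficient of $x^{n+l_0}$ gives
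$$
\pi_{l_0}(y)+\sum_{i=1}^{l_0}\pi_{l_0-i}(q^iy)\prod_{j=0}^{i-1}\frac{A(q^jy)}{B(q^jy)}=0
$$
at $y=q^n$, and hence identically in $y$. So $\pi_{l_0}$ vanishes at $1/a_1,\ldots,1/a_p$, although its degree is less than $p$. \qed

\noindent {\it Remarks.} 1) The closest earlier results known to us concern one function of one variable satisfying a first order equation $f(qz)=P(z)f(z)+Q(z)$. Bundschuh and Waldschmidt \cite{BW} treated entire solutions by the Gel'fond--Schneider method. For an integer base and under conditions on $f$, Duverney \cite{D} showed that only finitely many rational points of a fundamental annulus give a value of degree $\le d$. The idea of playing many progressions against the growth of $f$ is theirs. Statements in one variable do not reach Theorems 2 and 3, where several arguments or parameters vary independently. The $q$-version of the Siegel--Shidlovskii method \cite{AMV} treats individual points, but only for special equations and bases. The lack of a general method for series like $\Phi$ with generic parameters is pointed out in \cite{Z2}. Our formulation by lifting follows the theorems for $E$-functions \cite{Be} and Mahler functions \cite{AF}.

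\noindent 2) The extra hypothesis in part 3) of Theorem 2 is necessary. Put $y_k=L_k(z)+(-1)^kL_k(q/z)$. Then $y_2$ is a Weierstrass function of $\log z$ plus a constant, and $\partial y_k=y_{k+1}$. Hence $y_3y_6-y_4y_5=12y_3^3$.

\noindent 3) We bound the number of cosets but do not locate them. In particular we do not prove the irrationality of any prescribed value, such as $\z_q(k)$ itself. Nor do we prove transcendence, since $E$ may grow with $d$.

\medskip
\noindent {\it Proof of Theorem 1.} ~The monomials of degree $\le d$ in the $f_j$ form a $q$-system of bounded complexity, and regular points remain regular for it. So it is enough to treat linear relations $c\cdot f(\al)=0$, with $c\in K^m$ a row, and to lift them to relations $P\cdot f=0$ with $P\in K[z]^m$. We argue by induction on $r$, the case $r=0$ being trivial.

For $\nu\in\Z^r$ let $|\nu|=\max|\nu_i|$, and put $\G_n=\{(q^{\nu_1},\ldots,q^{\nu_r}):|\nu|\le n\}$. Let $\cP_N$ be the space of complex Laurent polynomials with exponents $|\nu|\le N$. We shall show that, if $S$ is a finite set of points at which some relation fails to lift to $T$, then $\G_nS$ lies on a hypersurface of degree $O(n)$, with a constant independent of $S$. The following zero estimate turns this into a statement on cosets.\footnote{The descending chain in its proof is Masser's device \cite{Ma}. Pairing such an estimate with an auxiliary function obtained without a Schwarz lemma goes back to Waldschmidt \cite{W}. The determinant in Step 4 below is in the manner of Siegel.}

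\medskip
\noindent {\bf Lemma 1.} \begin{em}For each integer $\la\ge1$ there are a finite set $\cH$ of proper subtori of $T$, containing $\{1\}$, and a number $M_0$, both depending only on $r$ and $\la$, with the following property. Let $S\subset T$ be a finite set, no two points of which are congruent modulo $\G H$ for any $H\in\cH$. If for every large $n$ some non-zero element of $\cP_{\la n}$ vanishes on $\G_nS$, then $\#S\le M_0$.\end{em}

\medskip
\noindent {\it Proof.} ~Put $\Lambda=2r^2\la$, and let $\cH$ consist of the proper subtori whose closures in ${\bf P}^r$ have degree $\le\Lambda^r$. Such a subtorus is defined by polynomials of degree $\le\Lambda^r$, and so, by the independence of characters, by binomials $z^\mu-z^\nu$ of degree $\le\Lambda^r$. Hence $\cH$ is finite.

Take $n=rk$ with $k$ large. There is a non-zero polynomial $R$ of total degree $\le\Lambda k$ vanishing on $\G_nS$. For $0\le j\le r$ put
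$$X_j=\{z\in T:\ R(\g z)=0\text{ for all }\g\in\G_{jk}\}.$$
Then $X_j\supset\G_{(r-j)k}S$ and $\G_kX_{j+1}\subset X_j$. The $p$-dimensional components of $X_j$ have total degree at most $(\Lambda k)^{r-p}$. This is B\'ezout's inequality \cite[Ex.~12.3.1]{F}, applied to $r-p$ general linear combinations of the equations.

Fix $\al\in S$. Let $d_j$ be the largest dimension of a component of $X_j$ meeting $\G_{(r-j)k}\al$. Since $r-1\ge d_0\ge\cdots\ge d_r\ge0$, there is $j<r$ with $d_j=d_{j+1}=:p$. Let $W$ be a $p$-dimensional component of $X_{j+1}$ meeting $\G_{(r-j-1)k}\al$. For $\g\in\G_k$ the variety $\g W$ lies in $X_j$ and meets $\G_{(r-j)k}\al$. It is therefore a component of $X_j$, and it has the same degree as $W$.

Let $H$ be the identity component of the stabilizer of $W$ in $T$, and let $\rho$ be the rank of the stabilizer of $W$ in $\G$. The map $z\mapsto(\log|z_i|)$ embeds $\G$ as a lattice and sends $H$ onto a real subspace of dimension $\dim H$. So $\rho\le\dim H\le p$. There are at least $k^{r-\rho}$ distinct varieties $\g W$, and hence
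$$k^{r-\rho}\deg W\le(\Lambda k)^{r-p}.$$
For $k>\Lambda^r$ this forces $\rho=\dim H=p$ and $\deg W\le\Lambda^r$. Thus $H\in\cH$, and $W$ is a $\G$-translate of $\al H$.

By the hypothesis on $S$, different points of $S$ give disjoint families $\{\g W\}$. Each pair $(j,p)$ therefore arises from at most $\Lambda^r$ points, and $\#S\le r^2\Lambda^r$. \qed

Next we study how relations move along an orbit. For $\g\in\G$, repeated use of (A) along a fixed shortest path gives $f(\g z)=A_\g(z)f(z)$. If $\g\in\G_n$, then $A_\g$ is a product of at most $rn$ matrices $A_i(\g'z)^{\pm1}$ with $\g'\in\G_n$. On rows $P\in K(z)^m$ define semilinear bijections $\tau_i$ by
$$\tau_iP(z)=P(\sigma_iz)A_i(z),\qquad\text{so that}\quad(\tau_iP\cdot f)(z)=(P\cdot f)(\sigma_iz).$$
Call a $K(z)$-subspace $\cS\subset K(z)^m$ {\it stable} if $\tau_i\cS\subset\cS$ for all $i$. Comparing dimensions, we then have $\tau_i\cS=\cS$. For $\al\in T(K)$, let $\cS_\al\subset K^m$ be the space of values at $\al$ of those elements of $\cS$ which are defined there. If $\cS$ is stable and $\al$ is regular, then $\cS_\al=\cS_{\sigma_i\al}A_i(\al)$, and so
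\begin{equation}\label{eq:move}
\cS_\al=\cS_{\g\al}\,A_\g(\al)\qquad(\g\in\G).
\end{equation}

The space $\cN=\{P:P\cdot f=0\}$ is stable. Clearing denominators, we see that every $c\in\cN_\al$ lifts to $T$. Call a regular point $\al\in T(K)$ {\it exceptional} if it carries a relation $c_\al\notin\cN_\al$, and fix such a $c_\al$ for each exceptional point.

\medskip
\noindent {\bf Lemma 2.} \begin{em}For each exceptional $\al$ there is a row $Q_\al\in K[z]^m$ with $Q_\al\cdot f\ne0$ which belongs to every stable subspace $\cS$ such that $c_\al\in\cS_\al$.\end{em}

\medskip
\noindent {\it Proof.} ~Let $\cS,\cS'$ be stable. For $\be$ outside some hypersurface we have $\dim(\cS_\be+\cS'_\be)=\dim(\cS+\cS')$. The orbit $\G\al$ is Zariski dense, so by \eqref{eq:move} this equality holds for $\be=\al$. In particular $\dim\cS_\al=\dim\cS$ for every stable $\cS$. Counting dimensions, we find that the inclusion $(\cS\cap\cS')_\al\subset\cS_\al\cap\cS'_\al$ is an equality. Hence there is a smallest stable subspace $\cS$ with $c_\al\in\cS_\al$. It is not contained in $\cN$, and we take for $Q_\al$ any polynomial row in $\cS\setminus\cN$. \qed

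\noindent {\bf Lemma 3.} \begin{em}There is an integer $\la$, depending only on the complexity of $f$, with the following property. If $S$ is any finite set of exceptional points, then for every large $n$ some non-zero element of $\cP_{\la n}$ vanishes on $\G_nS$.\end{em}

\medskip
\noindent {\it Proof.} ~Put
$$N=\la n,\quad L=(2N+1)^r,\quad U=\ell N^2,\quad V=\ell Nn=U/\la,\quad D=[K:\Q].$$
{\em In this proof the constants implied by $O(\ )$, and the lower bounds imposed on $\la$, depend only on the complexity.} All estimates are asserted for $n$ large in terms of $f$, $K$, $S$ and $\la$. Since $N/V\to0$, a factor $e^{CN}$ with $C$ depending on these data is then at most $e^V$.

The height of a tuple $\xi$ of elements of $K$ means $h(1:\xi)$. If this is $\le X$, then the entries have a common denominator $\le e^{DX}$ in $\Z$, their conjugates have modulus $\le e^{DX}$, and each non-zero entry has modulus $\ge e^{-DX}$.

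Suppose that no non-zero element of $\cP_N$ vanishes on $\G_nS$. Then there is a set $I\subset\G_nS$ of $L$ points for which the evaluation map ${\rm ev}:\cP_N\to\C^I$ is bijective. We shall derive a contradiction in four steps.

\smallskip
{\it Step 1: the points of $I$.} Write each $\be\in I$ as $\g\al$ with $\g\in\G_n$ and $\al\in S$, and put $c^\be=c_\al A_\g(\al)^{-1}$. Then $c^\be\ne0$ and $c^\be\cdot f(\be)=0$. The points of $\G_nS$ lie in the region $\lz z\le2\ell n$ and have height $O(\ell n)$. Hence $c^\be$ has height $O(\ell n^2)=O(V)$, and the tuple $(\be^\nu)_{|\nu|\le N}$ also has height $O(V)$.

Give $\cP_N$ the Euclidean norm on coefficients and $\C^I$ the usual one. The operator ${\rm ev}$ has norm $\le e^{O(V)}$. Its determinant is a non-zero element of $K$ of height $O(LV)$, so the product of its singular values is $\ge e^{-O(LV)}$. Put
$$\theta=\Big(1-\frac1{2m}\Big)^{1/r},\qquad \eta=\frac{(1-\theta)^2}{72\kappa},$$
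and let $t$ be the number of singular values less than $e^{-4\eta U}$. Comparing the two bounds, we get
\begin{equation}\label{eq:few}
tU=O(LV),\qquad\text{that is,}\qquad t=O(L/\la).
\end{equation}
Let $\pi$ be the orthogonal projection of $\cP_N$ onto the span of the corresponding $t$ singular vectors. Then
\begin{equation}\label{eq:sing}
\|R\|\le\|\pi R\|+e^{4\eta U}\|{\rm ev}\,R\|\qquad(R\in\cP_N).
\end{equation}

{\it Step 2: truncation.} Let $N'=\lfloor\theta N\rfloor$, and let $g$ be the column $(g_1,\ldots,g_m)$. By (B) and Cauchy's inequality on a torus with $\lz z=\ell|\nu|/(2\kappa)$, the coefficient of $z^\nu$ in $g$ is at most a constant times $\exp(-\ell|\nu|^2/(4\kappa))$. Let $\wt g$ be the part of $g$ with $|\nu|\le N-N'$. Take $\la\ge16r\kappa/(1-\theta)$. For $\lz z\le2\ell n$ and $|\nu|>N-N'$ we then have $|z^\nu|\le\exp(\ell|\nu|^2/(8\kappa))$. Summing over these $\nu$, we obtain
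\begin{equation}\label{eq:tail}
\|g(z)-\wt g(z)\|\le e^{-8\eta U}\qquad(\lz z\le2\ell n).
\end{equation}

{\it Step 3: the auxiliary function.} Fix a $\Z$-basis of the ring of integers ${\cal O}_K$. Consider the rows $P\in\cP_{N'}^m$ whose coefficients lie in ${\cal O}_K$ and have coordinates in $\{0,1,\ldots,B\}$. The number of coefficients is
$$m(2N'+1)^r\ge(m-1)L+L/3,$$
because $m\theta^r=m-1/2$. To each $P$ we attach two data.

First, the condition $P(\be)\in Kc^\be$ for all $\be\in I$ is the vanishing of $(m-1)L$ linear forms in the coefficients of $P$. By Step 1 we may take the coefficients of these forms in ${\cal O}_K$, with conjugates $\le e^{O(V)}$. The tuple of their values has at most $(Be^{O(V)})^{D(m-1)L}$ possibilities.

Secondly, $P\cdot\wt g$ belongs to $\cP_N$ and has norm $\le Be^V$. Cut the ball of this radius in the image of $\pi$ into at most $(Be^{O(U)})^{2t}$ cells of diameter $\le e^{-3\eta U}$, and record the cell containing $\pi(P\cdot\wt g)$.

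By \eqref{eq:few} we have $2t\le L/6$ for large $\la$, and the two data together have at most
$$B^{D(m-1)L+L/6}\,e^{O(LV)}$$
possibilities. There are more than $B^{D(m-1)L+DL/3}$ rows. So for a suitable $B=e^{O(V)}$ two different rows have the same data. Their difference, which we now call $P$, is non-zero, its tuple of coefficients has height $O(V)$, and
$$P(\be)\in Kc^\be\quad(\be\in I),\qquad\|\pi(P\cdot\wt g)\|\le e^{-3\eta U}.$$

The holomorphic function $F=P\cdot g=g_0\,(P\cdot f)$ vanishes on $I$. By \eqref{eq:tail} it differs from $P\cdot\wt g$ by at most $e^{O(V)-8\eta U}$ on $\lz z\le2\ell n$. Hence $\|{\rm ev}(P\cdot\wt g)\|\le e^{O(V)-8\eta U}$, and \eqref{eq:sing} gives $\|P\cdot\wt g\|\le e^{O(V)-3\eta U}$. Therefore
\begin{equation}\label{eq:small}
|F(z)|\le e^{O(V)-3\eta U}\qquad(\lz z\le2\ell n).
\end{equation}

{\it Step 4: the lower bound.} Let $\cS$ be the $K(z)$-span of the rows $wP$, where $w$ runs over the words of length $<m$ in $\tau_1,\ldots,\tau_r$, the empty word included. The spans obtained from words of length $\le0,1,2,\ldots$ increase strictly until they become stable. So $\cS$ is stable.

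Since ${\rm ev}$ is injective, $P(\be)\ne0$ for some $\be=\g\al\in I$. Then $c^\be\in\cS_\be$, and so $c_\al\in\cS_\al$ by \eqref{eq:move}. Lemma 2 now shows that $\cS$ contains $Q_\al$. This row belongs to a finite list which does not depend on $n$.

We have $wP(z)=P(\g_wz)A_w(z)$ and $(wP\cdot f)(z)=(P\cdot f)(\g_wz)$, where $\g_w\in\G_m$ and the matrix $A_w$ depend only on $w$. Let $\delta\in K[z]$ be a common denominator of the $A_w$. The rows $\delta\cdot wP$ lie in $\cP_{2N}^m$, and the tuple of their coefficients has height $O(V)$. Choose among them a basis of $\cS$, and a non-zero maximal minor $\Delta$ of this basis. Cramer's rule gives $\Delta Q_\al=\sum_w\Delta_w\,\delta\cdot wP$, where $\Delta_w$ is the same minor with the row $\delta\cdot wP$ replaced by $Q_\al$. Multiplying by $f$, we find
\begin{equation}\label{eq:cramer}
\Delta(z)\,(Q_\al\cdot f)(z)=\delta(z)\sum_w\Delta_w(z)\,\frac{F(\g_wz)}{g_0(\g_wz)}.
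\end{equation}

Fix, independently of $n$, a closed polydisc $\Omega\subset T$ on which none of the finitely many non-zero functions $g_0(\g z)$ $(\g\in\G_m)$ and $Q_{\al'}\cdot g$ $(\al'\in S)$ vanishes. On $\Omega$ we have $|\Delta_w|\le e^{O(V)}$. So \eqref{eq:small} and \eqref{eq:cramer} give
$$\max_\Omega|\Delta|\le e^{O(V)-3\eta U}.$$
Multiply $\Delta\in\cP_{2mN}$ by a monomial to make it a polynomial, and apply Cauchy's inequalities at the centre of $\Omega$. This shows that every coefficient of $\Delta$ is at most $e^{CN}\max_\Omega|\Delta|$, with $C$ independent of $n$. But $\Delta$ has a non-zero coefficient of height $O(V)$, and its modulus is $\ge e^{-O(V)}$. Hence $3\eta U\le O(V)=O(U/\la)$, which is false for large $\la$. This proves Lemma 3. \qed

We can now finish the induction. Take $\la$ from Lemma 3, and $\cH$ and $M_0$ from Lemma 1. A set of exceptional points which are pairwise incongruent modulo every $\G H$ $(H\in\cH)$ has at most $M_0$ elements. If $S$ is a maximal such set, then every exceptional point lies in one of the sets
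$$\G\al_0H\qquad(\al_0\in S,\ H\in\cH).$$
The coset $T$ serves for all regular points which are not exceptional. It remains to treat the regular points of $T(K)$ in one set $\G\al_0H$.

Fix an isomorphism $\varphi:(\C^*)^p\to H$ given by monomials and depending only on $H$. Here $p<r$. We claim that $f^*(x)=f(\al_0\varphi(x))$ is a $q$-system over $K$, with complexity bounded in terms of that of $f$.

Property (A) holds with the matrices $A_\g(\al_0\varphi(x))$, where $\g$ runs over the images under $\varphi$ of the standard generators of $(q^{\Z})^p$. They are defined and invertible because $\al_0$ is regular. For (B), let $\nabla=\prod(z_i\,\partial/\partial z_i)^{\mu_i}$ be of least order such that $\nabla g_0$ does not vanish identically on $\al_0H$. By Leibniz's rule, $\nabla g_j=f_j\nabla g_0$ at every point of $\al_0H$ where $f$ is holomorphic. By Cauchy's inequality, the functions $(\nabla g_j)(\al_0\varphi(x))$ satisfy the bound in (B), with $\kappa$ multiplied by a constant depending only on $\varphi$. This proves the claim. Moreover, if $\be=\al_0\varphi(x)\in T(K)$ is regular for $f$, then $x\in(K^*)^p$ and $x$ is regular for $f^*$.

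Apply the induction hypothesis to $f^*$, and carry the resulting cosets into $T$ by $x\mapsto\al_0\varphi(x)$. The inverse of this map is given by monomials in $z/\al_0$. We obtain boundedly many cosets such that each regular $\be\in\al_0H\cap T(K)$ lies on a $\G$-translate $Z$ of one of them, and all linear relations at $\be$ lift to $Z$.

Finally, let $c$ be a relation at $\al=\g\be$. Then $cA_\g(\be)$ is a relation at $\be$, and it lifts to a row $P$ on $Z$. The row
$$P(\g^{-1}z)\,A_\g(\g^{-1}z)^{-1}$$
is defined at $\al$, takes the value $c$ there, and annihilates $f$ on $\g Z$ near $\al$. Multiplying it by a denominator whose value at $\al$ is $1$, we get a lift of $c$ to $\g Z$. Since $\#S$ and $\cH$ are bounded in terms of the complexity, so is the total number of cosets used. Theorem 1 is proved. \qed

\end{document}
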